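\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\one{{\mathbf 1}}
\def\ML{{\mathcal L}}
\def\ME{{\mathcal E}}
\def\MF{{\mathcal F}}
\def\MP{{\mathcal P}}
\def\MS{{\mathcal S}}
\def\MD{{\mathcal D}}
\def\ve{\varepsilon}
\def\vp{\varphi}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title[Stationary Distributions in High and Infinite Dimensions]{Locality and Classification of Stationary Distributions of Reflected Brownian Motions in High and Infinite Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

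\begin{document}

\begin{abstract}
The stationary distribution of an obliquely reflected Brownian motion is characterized by linear inequalities that involve all of its coordinates at once. We show that, for the reflected Brownian motions that model single-class queueing networks, it is nevertheless determined locally. Under uniform bounds on the data, the stationary state of a node is approximated by its state in the subnetwork within distance $r$, with the rest of the network replaced by its mean flow. The error tends to zero with $r$ at a rate that does not depend on the number of nodes. No product form, spatial symmetry or uniform contraction of the routing matrix is assumed. For networks with infinitely many nodes we find all stationary distributions: the extremal ones correspond one-to-one to the positive solutions of the traffic equation that satisfy a non-explosion condition. Both results rest on a law of large numbers for the boundary local time that is uniform over networks.
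\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background and Motivation}

A reflected Brownian motion (RBM) in the orthant $\R_+^V$ is a process of the form $Z=Z(0)+X+RL$, where $X$ is a Brownian motion with drift $\mu$ and covariance $\Gamma$, and $L_x$ increases only when $Z_x=0$. We consider the case introduced by Harrison and Reiman \cite{HR}, in which $R=I-Q$ and $Q^T$ is substochastic. Such an RBM describes the queue lengths of a single-class network in heavy traffic \cite{Rei}. The elements of $V$ are then the nodes, $Q^T$ is the routing matrix, and $L_x$ measures the idleness of node $x$. It also describes the gaps between ranked Brownian particles \cite{PP,Sar}. In both applications the main object of interest is the stationary distribution.

Kang and Ramanan \cite{KR} proved that reflected stochastic differential equations and submartingale problems are equivalent in piecewise smooth domains. One purpose of that equivalence was to make available the characterization of stationary distributions in \cite{KR14}. For finite $V$, Corollary 1 of \cite{KR} says that a probability measure $\pi$ is stationary exactly when it does not charge the boundary and
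\begin{equation}\label{bar}
\int\Big(\langle\mu,\nabla f\rangle+\frac12\sum_{x,y}\Gamma_{xy}\,\partial_x\partial_yf\Big)d\pi\le0
\end{equation}
for all $f\in C_c^2$ with $\langle Re_x,\nabla f\rangle\ge0$ on each face $\{z_x=0\}$. This leaves open two basic questions about large systems.

The first concerns \emph{locality}. One statistic of the stationary process is always easy to compute: the vector $\ell$ of mean growth rates of $L$ solves the linear \emph{traffic equation} $R\ell=-\mu$. Under the skew-symmetry condition of Harrison and Williams \cite{HW}, $\pi$ is a product of exponential laws, and the law of $Z_x$ feels the rest of the network only through $\ell_x$. In general, \eqref{bar} is a problem in $|V|$ variables with no known solution formula, and numerical methods such as that of \cite{DH} become expensive as $|V|$ grows. Large networks are therefore analyzed by heuristics that cut them into small pieces \cite{Whi,DNR}. Is it true that, once $\ell$ is known, the stationary behavior of a node depends essentially on a bounded part of the network?

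The second concerns \emph{classification}. When $V$ is infinite there may be many stationary distributions, and one would like to know all of them. Even for the chain $V=\N$, Sarantsev and Tsai \cite{ST} found a one-parameter family, which disproved a uniqueness conjecture of Pal and Pitman \cite{PP}, and they conjectured that their list is complete.

We answer both questions for networks on general graphs of bounded degree, without skew-symmetry. Theorem \ref{thm:local} shows that replacing the network outside a ball by its mean flow changes the stationary state at the center by a small amount, uniformly in the size of the network. Thus, for a prescribed accuracy, \eqref{bar} has to be solved only in a bounded dimension. Theorem \ref{thm:class} identifies the extremal stationary distributions of an infinite network with an explicit set of solutions of the traffic equation. It assumes neither moments nor spatial homogeneity of the stationary distribution. Theorem \ref{thm:conv} gives convergence to these distributions.

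Earlier results on high-dimensional RBMs that depend mildly, or not at all, on the dimension \cite{BC,BCSG,BB} concern convergence in time and simulation. They use a uniform contraction property of $Q$ or the special structure of the Atlas model. Uniform contraction fails already for a long line of queues in tandem, and for large boxes in a lattice. For infinite chains of particles, stationary distributions of product form were constructed in \cite{PP,Sar,Sar2,ST}; see also \cite{BBR} for recent work on two-sided chains. Convergence was studied in \cite{Sar,DJO}. Banerjee and Budhiraja \cite{BBu} proved that the distributions of \cite{ST} are extremal and, under an integrability condition, that there are no others of product form. Complete classifications were obtained for independent particles by Ruzmaikina and Aizenman \cite{RA}, and for certain zero-range processes by Andjel \cite{And}. See \cite{MP} for infinitely many queues in tandem and \cite{RS} for uniqueness criteria in infinite open networks. To our knowledge, the literature contains neither a locality theorem nor a classification for RBMs on general graphs when there is no product form.

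Our proofs compare two solutions driven by the same Brownian motion and track the annihilation of discrepancies of opposite signs. This is the coupling method of Liggett \cite{Lig}, also used in \cite{And,MP}. On a transient graph the method leaves a gap: far from a given node the two solutions could be ordered over long periods, with an order that changes slowly in time. We exclude this by a law of large numbers for $L_x$ whose rate is the same at every node of every network. It has two ingredients. First, $\E L_x(t)$ is, up to a linear term, a convex function of $\sqrt t$ for every initial state. This is a stochastic analogue of the regularizing effect of homogeneity found by B\'enilan and Crandall \cite{BCr}. Second, linear programming duality and Gaussian concentration bound the variance of $L_x(t)$ in terms of its own mean growth rate.

\subsection{Outline of the Paper}

Section \ref{sec:model} defines the networks and the processes, and Section \ref{sec:main} states the results. The estimates at a single node are proved in Section \ref{sec:node}, and the coupling is analyzed in Section \ref{sec:couple}. Theorem \ref{thm:local} is proved in Section \ref{sec:local}, and Theorems \ref{thm:class} and \ref{thm:conv} in Section \ref{sec:class}. The appendices show that stationary rates are finite and verify the examples.

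\subsection{Common Notation}

Inequalities, minima, positive parts and reciprocals of vectors are taken coordinatewise. We write $e_y$ for a coordinate vector, $\one$ for the vector of ones, and $Q_\Lambda$ for the restriction of a matrix $Q$ to $\Lambda\times\Lambda$. The increment of a path is $K[s,t]=K(t)-K(s)$. The $L^p$ norm of a random variable is $\|\cdot\|_p$. Unless stated otherwise, the positive constants $c,C,C_0,\dots$ depend only on the parameter $\kappa$ below, and $C_p$ depends only on $\kappa$ and $p$.

\section{Brownian Networks}\label{sec:model}

\subsection{A Class of Networks}

Let $V$ be a finite or countable set, let $Q$ be a nonnegative matrix on $V$ with zero diagonal, let $\Gamma$ be a symmetric matrix, and put $R=I-Q$.

\begin{defn}[{\bf Network}]\label{def:net}
Let $\kappa\in(0,1)$. We call $(V,Q,\Gamma)$ a \emph{$\kappa$-network} if there is $d\in[\kappa,1/\kappa]^V$ such that:
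\begin{enumerate}
\item[1.] $Q^T\one\le\one$, $Qd\le d$, and each row and column of $Q$ has at most $1/\kappa$ nonzero entries;
\item[2.] $\sum_{k<n}(Q^k)_{xy}\le\sqrt n/\kappa$ for all $x,y\in V$ and $n\ge1$;
\item[3.] $\kappa\,\ME(v)\le\langle v,\Gamma v\rangle\le\ME(v)/\kappa$ for all finitely supported $v$, where $\ME(v)=\sum_xd_xv_x(R^Tv)_x$.
\end{enumerate}
\end{defn}

Nodes $x,y$ are neighbors if $Q_{xy}+Q_{yx}>0$, and $B_r(y)$ is the closed ball for the graph distance. We put $D=\operatorname{diag}(d)$. Expanding the square gives
\begin{equation}\label{energy}
2\ME(v)=\sum_{x,y}d_yQ_{xy}(v_x-v_y)^2+\sum_x\chi_xv_x^2,\qquad \chi=DR^T\one+Rd\ge0.
\end{equation}
The restriction of a $\kappa$-network to a subset is again a $\kappa$-network. If $V$ is finite, property 2 forces the spectral radius of $Q$ to be less than one. Then $R^{-1}=\sum_kQ^k$, and a vector $u\ge0$ with $u\le Qu$ or $u\le Q^Tu$ must vanish. Also $\Gamma$ is nonsingular, since by \eqref{energy} a null vector would give a connected component on which $Q^T\one=\one$.

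\begin{remark}\label{rem:net}
In queueing terms, $d$ is the vector of throughputs and $Rd$ the vector of external arrival rates. The heavy traffic covariance of \cite{Rei} is
\[
\langle v,\Gamma v\rangle=\sum_xc^2_{a,x}(Rd)_xv_x^2+\sum_xd_x\big(c^2_{s,x}(R^Tv)_x^2+(Q^Tv^2)_x-(Q^Tv)_x^2\big),
\]
where $c_{a,x}$ and $c_{s,x}$ are the coefficients of variation of the interarrival and service times. It equals $2\ME(v)$ when they are all $1$. So property 3 holds when they are bounded above and away from zero.

Property 2 only excludes traps. Given property 1, it holds with a smaller $\kappa$ if from every node there is a self-avoiding path, along edges with $Q_{xy}+Q_{yx}\ge\kappa$, that is infinite or ends at a node with $\chi_x\ge\kappa$. This is checked in Appendix \ref{ap:ex}.
\end{remark}

Let $W$ be a driftless Brownian motion with covariance $\Gamma$, and let $X(t)=\mu t+W(t)$. We always assume that the drift is \emph{admissible}, meaning that
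\begin{equation}\label{adm}
\mu\le Rh\qquad\text{for some }h\in\R_+^V.
\end{equation}
This holds if $V$ is finite, if $\mu\le0$, or if $\mu=-R\ell$ with $\ell$ bounded. In the last case, take for $h$ a large multiple of $d$ minus $\ell$.

\subsection{The Minimal Regulator}

Let $L$ have continuous nondecreasing coordinates with $L(0)=0$. We say that $(Z,L)$ \emph{solves the reflection equation at $x$} if
\begin{equation}\label{sp}
Z_x=Z_x(0)+X_x+(RL)_x\ge0,\qquad\int_0^\infty Z_x\,dL_x=0.
\end{equation}
Equivalently, $L_x(t)=\sup_{s\le t}\big((QL)_x(s)-Z_x(0)-X_x(s)\big)^+$. For a family $\omega=(\omega_x)$ of locally bounded paths, let $\ML(\omega)$ be the increasing limit of the iterates, started at $0$, of the map
\[
K\mapsto\Big(t\mapsto\sup_{s\le t}\,(QK(s)-\omega(s))^+\Big).
\]
This is the least fixed point with values in $[0,\infty]$. Let $\ML^\Lambda$ be the same map for the restriction to $\Lambda$, extended by zero outside $\Lambda$. A coordinate of an iterate involves finitely many nodes, so $\ML^\Lambda\uparrow\ML$ as $\Lambda\uparrow V$. For finite $V$ and continuous $\omega$ with $\omega(0)\ge0$, the reflection equation with input $\omega$ has a unique solution \cite{HR}, and its regulator is $\ML(\omega)$.

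Call $K$ \emph{feasible} for $\omega$ on $O\subseteq V$ if it is nonnegative and nondecreasing and $\omega+K\ge QK$ on $O$. If $O$ is not mentioned, it is $V$.

\begin{lemma}\label{lem:reg}
The map $\ML$ has the following properties.
\begin{enumerate}
\item[1.] If $K$ is feasible on $O$ and $K\ge\ML(\omega)$ off $O$, then $K\ge\ML(\omega)$.
\item[2.] $\ML$ is nonincreasing, positively homogeneous and subadditive, hence convex. For finite $V$ it is Lipschitz in the uniform norm.
\item[3.] If $L=\ML(\omega)$ is finite and $Z=\omega+RL$, then $L[s,s+\cdot]=\ML(Z(s)+\omega[s,s+\cdot])$ for $s\ge0$.
\item[4.] Let $\omega,\omega'$ be continuous with $\omega(0)\ge0$ and $\ML(\omega)<\infty$. If $\omega'-\omega$ is nonnegative and nondecreasing, then so is $\ML(\omega)-\ML(\omega')$, and $\omega+R\ML(\omega)\le\omega'+R\ML(\omega')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Property 1 and the first part of property 2 follow by induction on the iterates. For the Lipschitz bound, note that $\ML(\omega)+R^{-1}\sup_{s\le\cdot}|\omega(s)-\omega'(s)|$ is feasible for $\omega'$. Property 3 follows from property 1, because increments and concatenations of feasible paths are feasible. For finite $V$, property 4 is the comparison theorem of Kella and Whitt \cite{KW}. It passes to the limit $\Lambda\uparrow V$.
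\end{proof}

\begin{defn}[{\bf RBM}]
Let $\MS$ be the set of $z\in\R_+^V$ for which $\ML(z+X)$ is almost surely finite. The \emph{RBM} started at $z\in\MS$ is $Z=z+X+RL$ with $L=\ML(z+X)$.
\end{defn}

Thus the infinite network is the limit of its finite restrictions, as in the approximative version of \cite{Sar}. By Lemma \ref{lem:reg}(3), $Z$ is a Markov process on $\MS$. Its coordinates are continuous by Lemma \ref{lem:osc} below, so it solves \eqref{sp}. We write $\P_z$ for its law, and $\P_\pi$ when $Z(0)$ has law $\pi$.

We often use \emph{Brownian scaling}. For $\lambda>0$, the process $\lambda Z(\cdot/\lambda^2)$ is an RBM on the same network, with initial state $\lambda z$ and drift $\mu/\lambda$. The vector $h$ and all mean growth rates are divided by $\lambda$.

\subsection{Rate Vectors and Truncations}

A \emph{rate vector} is an $\ell\in(0,\infty)^V$ with $R\ell=-\mu$. We associate with it the vector $\vp=\ell+h$, which satisfies
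\begin{equation}\label{phi}
Q\vp\le\vp,\qquad \ell\le\vp,\qquad|\mu|\le\vp.
\end{equation}
A stationary distribution $\pi$ \emph{has rate $\ell$} if $L(t)/t\to\ell$ $\P_\pi$-almost surely.

\begin{defn}[{\bf Conservative Rate Vector}]\label{def:cons}
A rate vector $\ell$ is \emph{conservative} if there is no nonzero $u$ such that
\[
0\le u\le\ell\qquad\text{and}\qquad\inf\{\ell_x(Qu-u)_x:\ u_x>0\}>0.
\]
\end{defn}

When $\mu=0$, the quantity $\ell_x(Qu-u)_x$ is the generator of the Markov chain with jump rates $\ell_xQ_{xy}\ell_y$, applied to $u/\ell$. The definition is modeled on the maximum principle that characterizes non-explosion \cite{PRS}. It does not involve $\Gamma$. Every bounded rate vector is conservative: if $\theta=\sup_x u_x/d_x>0$, then $(Qu-u)_x\le\theta d_x-u_x$, and the right side can be made arbitrarily small.

We use the following results of \cite{HW}. A finite network with drift $-R\ell$, where $\ell>0$, has a unique stationary distribution, under which $\E L(t)=\ell t$. If $\Gamma$ is a multiple of $RD+DR^T$, this distribution is the product of exponential laws with means $\Gamma_{xx}/(2\ell_x)$.

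Now take $W$ two-sided and start a finite network with drift $-R\ell$ at $0$ at time $-T$. By Lemma \ref{lem:reg}, its state at time $t$ increases with $T$ and is dominated in law by the stationary distribution. We call the limit as $T\to\infty$ the \emph{stationary RBM driven by $W$}.

Given a rate vector $\ell$ and a finite $\Lambda\subseteq V$, the \emph{truncation} $Z^\Lambda$ is the stationary RBM driven by $W$ on the restriction to $\Lambda$, with drift $-R_\Lambda\ell\le\mu$. It solves \eqref{sp} at the nodes of $\Lambda$ when $L_x(t)$ is replaced by $\ell_xt$ for $x\notin\Lambda$. For chains, a related modification of the drift was used in \cite{ST}.

\section{Main Results}\label{sec:main}

\begin{theorem}[{\bf Locality}]\label{thm:local}
There is an absolute constant $\alpha>0$ with the following property. Consider a finite $\kappa$-network with drift $-R\ell$, where $0<\ell\le1/\kappa$, and let $Z$ be the stationary RBM driven by $W$. Let $y$ be a node with $\ell_y\ge\kappa$, and let $\Lambda\supseteq B_r(y)$ with $r\ge2$. Then, for every $p\ge1$,
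\[
\E Z_y(0)^p\le C_p\qquad\text{and}\qquad\E|Z_y(0)-Z^\Lambda_y(0)|^p\le C_p(\log r)^{-\alpha}.
\]
\end{theorem}

The constants do not depend on $|V|$, and $|B_r(y)|$ is bounded in terms of $r$ and $\kappa$. Apart from the choice of units, the condition on $\ell$ says that no node has much more spare capacity than $y$. Other nodes may be arbitrarily close to saturation. Some such condition is to be expected, because a long stretch of lightly loaded nodes transmits variability from far upstream \cite{SW}. We do not expect the logarithmic rate to be sharp.

\begin{corollary}\label{cor:cov}
In the setting of Theorem \ref{thm:local}, suppose that $\Gamma$ vanishes on pairs of nodes at distance greater than $r_0$. If $\ell_x,\ell_y\ge\kappa$ and the distance from $x$ to $y$ exceeds $2r+r_0$, then $|\Cov(Z_x(0),Z_y(0))|\le C(\log r)^{-\alpha/2}$.
\end{corollary}

\begin{proof}
The truncations to $B_r(x)$ and $B_r(y)$ are driven by independent Brownian motions. Apply Theorem \ref{thm:local} with $p=2$ to each of them.
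\end{proof}

\begin{theorem}[{\bf Classification}]\label{thm:class}
Consider a $\kappa$-network with admissible drift.
\begin{enumerate}
\item[1.] For every conservative rate vector $\ell$ there is exactly one stationary distribution $\pi_\ell$ with rate $\ell$. It is the limit of the laws of $Z^\Lambda(0)$ as $\Lambda\uparrow V$. If $\ell\le\ell'$, then $\pi_\ell$ stochastically dominates $\pi_{\ell'}$.
\item[2.] The $\pi_\ell$ are precisely the extremal stationary distributions, and every stationary distribution is a mixture of them. In particular, a stationary distribution exists if and only if a conservative rate vector exists.
\item[3.] If $\Gamma=RD+DR^T$, then $\pi_\ell$ is the product of exponential laws with means $d_x/\ell_x$.
\end{enumerate}
\end{theorem}

Here and below, convergence of laws refers to finite sets of coordinates.

\begin{theorem}[{\bf Convergence}]\label{thm:conv}
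In the setting of Theorem \ref{thm:class}, let $z\in\MS$, and suppose that $L(t)/t$ converges in $\P_z$-probability to a conservative rate vector $\ell$. Then $t^{-1}\int_0^t\P_z(Z(s)\in\cdot)\,ds$ converges to $\pi_\ell$. If $\mu\le0$, the law of $Z(t)$ itself converges to $\pi_\ell$.
\end{theorem}

The following two consequences are verified in Appendix \ref{ap:ex}.

\begin{corollary}\label{cor:lattice}
Let $V=\Z^n$ with $n\ge1$, $\mu=0$, $d=\one$ and $Q_{xy}=q(x-y)$, where $q$ is the finitely supported step law of an irreducible random walk and $q(0)=0$. Let $\Gamma$ satisfy property 3 of Definition \ref{def:net}. Then there is a random field $\zeta$ such that the extremal stationary distributions are exactly the laws of $\lambda\zeta$, $\lambda>0$. If $\Gamma$ is translation invariant, so is every stationary distribution.
\end{corollary}

\begin{remark}\label{rem:rank}
Consider the gaps of the infinite ranked particle system of \cite{Sar} with symmetric collisions, bounded drifts $b_k$, and variances $\sigma_k^2$ bounded above and away from zero. Its rate vectors are the positive vectors of the form $\ell_k=2(b_1+\dots+b_k)+ak$, and all of them are conservative. For $\sigma_k\equiv1$, Theorem \ref{thm:class} gives the list conjectured in \cite{ST}.
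\end{remark}

\section{Estimates at a Single Node}\label{sec:node}

Fix $y\in V$ and $z\in\MS$, and put
\[
N(t)=L_y(t)+h_yt,\qquad g(t)=g_z(t)=\E_zN(t).
\]
No constant in this section depends on $y$, $z$, $\mu$ or $h$.

\subsection{A Convexity Property}

\begin{lemma}\label{lem:conv}
The function $\sigma\mapsto g(\sigma^2)$ is convex on $\R_+$, and $\E\ML_y(z+W)(t)\le g(t)$. For $\rho\ge1$, the variable $\ML_y(z/\rho+X)(t)+h_yt$ is stochastically dominated by $N(\rho^2t)/\rho$. In particular, $z/\rho\in\MS$.
\end{lemma}

\begin{proof}
Write $\mu\,\mathrm{id}$ for the path $t\mapsto\mu t$, and let
\[
\Psi(b,\sigma)=\ML_y(z+b\mu\,\mathrm{id}+\sigma W)(1)+bh_y.
\]
This function is jointly convex. By \eqref{adm}, $h\,\mathrm{id}$ is feasible for $-\mu\,\mathrm{id}$. Subadditivity therefore shows that $\Psi$ is nondecreasing in $b$. Hence $\Psi(\sigma^2,\sigma)$ is convex in $\sigma$. By a linear change of time it has the law of $N(\sigma^2)$. Likewise, $\ML_y(z+W)(t)$ has the law of $\Psi(0,\sqrt t)\le\Psi(t,\sqrt t)$. The last variable in the lemma has the law of $\Psi(\rho t,\rho\sqrt t)/\rho\le\Psi(\rho^2t,\rho\sqrt t)/\rho$.
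\end{proof}

The function $g$ is finite when $V$ is finite, and Proposition \ref{prop:conc} shows that it is always finite. Let $\gamma=\gamma_z$ be its right derivative. Since $g(0)=0$, convexity gives
\begin{equation}\label{mono}
\sqrt t\,\gamma(t)\text{ is nondecreasing},\quad g(t)\le2t\gamma(t),\quad g(s)\le\sqrt{s/t}\,g(t)\ \text{ for }s\le t.
\end{equation}
It also shows that if $g(t)/t$ has a limit in $[0,\infty]$, then $\gamma(t)$ has the same limit.

\subsection{Concentration}

For finite $V$, let $\MP_y=\{v\ge0:R^Tv\le e_y\}$. This polytope contains the dual variables of the reflection problem. The next lemma shows that a dual variable cannot be large unless its cost $\langle v,z\rangle$ or the mean regulator is large.

\begin{lemma}\label{lem:dual}
Let $V$ be finite and $v\in\MP_y$. Then $\max_xv_x=v_y$ and $\langle v,\Gamma v\rangle\le Cv_y$. Moreover, there is $C_0\ge1$ such that
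\begin{equation}\label{dual}
\sqrt t\,v_y\le C_0\big(\langle v,z\rangle+g(t)+\sqrt t\big),\qquad t>0.
\end{equation}
\end{lemma}

\begin{proof}
The vector $u=(v-v_y\one)^+$ satisfies $u\le Q^Tu$, so it vanishes. Also $\ME(v)\le d_yv_y$, which gives the second claim.

Put $M=v_y$ and $n=\lfloor(\kappa M/4)^2\rfloor$. We may assume that $n\ge1$. Let $O=\{x:v_x>M/2\}$ and $G=\sum_kQ_O^k$. On $O$, the vector $u=v-\frac M2\one$ satisfies $u\le e_y+Q_O^Tu$, so $G_{yy}\ge M/2$. The vector $u=(Ge_y-G_{yy}d/d_y)^+$ satisfies $u\le Q_Ou$, so $G_{xy}\le G_{yy}d_x/d_y$. By property 2 of Definition \ref{def:net},
\[
G_{yy}=\sum_{k<n}(Q_O^k)_{yy}+(Q_O^nG)_{yy}\le\frac M4+G_{yy}\frac{(Q_O^nd)_y}{d_y}.
\]
Hence $(Q_O^kd)_y\ge(Q_O^nd)_y\ge d_y/2$ for $k\le n$.

Let $K=\ML(z+W)$, $f(s)=\E K(s)$ and $\tau=t/n$. The fixed point equation gives
\[
K_x(s+\tau)\ge(QK(s))_x-z_x-\min_{[s,s+\tau]}W_x .
\]
Since $\Gamma_{xx}\ge\kappa^2$, it follows that $f(s+\tau)\ge Q_Of(s)-z+c\sqrt\tau\,d$ on $O$. Iterating $n$ times,
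\[
g(t)\ge f_y(t)\ge\sum_{k<n}\big(Q_O^k(c\sqrt\tau\,d-z)\big)_y\ge\tfrac12cd_y\sqrt{nt}-\langle v,z\rangle.
\]
The last step uses $\sum_{k<n}(Q_O^k)_{yx}\le M/4\le v_x$ for $x\in O$. As $\sqrt n\ge cM$, this proves \eqref{dual}.
\end{proof}

\begin{prop}[{\bf Concentration}]\label{prop:conc}
The function $g$ is finite, and
\begin{equation}\label{var}
\Var_zN(t)\le C\big(t+t^{3/2}\gamma(t)\big).
\end{equation}
If $t<u$ and $\P_z(N(u)\le b)\ge1/2$, then
\begin{equation}\label{median}
g(t)\le b+Cu^{3/2}/(u-t).
\end{equation}
If $V$ is finite, then for $p\ge2$ and for every vector $\beta\ge0$ with $\sum_x\beta_x\le\sqrt t/(2C_0)$,
\begin{gather}
\|N(t)-g(t)\|_p\le C_p\big(t^{1/2}+t^{1/4}\|N(4t)\|_{p/2}^{1/2}\big),\label{lp}\\
\E\ML_y(z-\beta+X)(t)\le g(4t)+\sqrt t.\label{deficit}
\end{gather}
\end{prop}

\begin{proof}
Assume first that $V$ is finite. Let $t_j=jt/n$, and replace $X$ by the step path with values $X(t_j)$. By Lemma \ref{lem:reg}(1), the regulator at $(y,t)$ is then the minimum of $K_y(n)$ subject to
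\[
0\le K(0)\le\dots\le K(n),\qquad z+X(t_j)+RK(j)\ge0\quad(0\le j\le n).
\]
By linear programming duality it equals
\begin{equation}\label{lpdual}
F_n(z)=\max\Big\{-\langle v^0,z\rangle-\sum_{j=1}^n\langle v^j,X[t_{j-1},t_j]\rangle:\ v^j\in\MP_y,\ v^0\ge\dots\ge v^n\Big\}.
\end{equation}
For a Lipschitz function $F$ of a standard Gaussian vector, $\|F-\E F\|_p\le C_p\|\,|\nabla F|\,\|_p$ \cite[Theorem 2.2]{Pis}. Here the squared gradient is $\frac tn\sum_j\langle v^j,\Gamma v^j\rangle\le Ctv^0_y$, where $(v^j)$ is a maximizer. Using the same $(v^j)$ in \eqref{lpdual} for the state $(1-\ve)z$ gives $\ve\langle v^0,z\rangle\le F_n((1-\ve)z)-F_n(z)$. We apply \eqref{dual} and let $n\to\infty$, using the Lipschitz property of $\ML$. The result is
\[
\E|N(t)-g(t)|^p\le C_p\,t^{p/4}\,\E\big(\Theta_\ve+g(t)+\sqrt t\big)^{p/2},
\]
where $\Theta_\ve=\ve^{-1}\big(\ML_y((1-\ve)z+X)(t)-L_y(t)\big)$.

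By Lemma \ref{lem:conv}, $\Theta_{1/2}$ is stochastically dominated by $N(4t)$. This gives \eqref{lp}. The same lemma gives $\E\Theta_\ve\le\ve^{-1}\big(g(t/(1-\ve)^2)-g(t)\big)$, which tends to $2t\gamma(t)$ as $\ve\downarrow0$. With $p=2$ and \eqref{mono}, this gives \eqref{var}.

For \eqref{median} we may assume that $g(t)-b$ exceeds a large multiple of $\sqrt u$. For $s\in[t,u]$ we have $\frac12(g(s)-b)^2\le\Var N(s)$. So \eqref{var} yields $\gamma(s)\ge cu^{-3/2}(g(s)-b)^2$. Integrating, $1/(g(t)-b)\ge cu^{-3/2}(u-t)$.

For a constant path, duality and Lemma \ref{lem:dual} give
\[
\ML_y(z/2-\beta)=\max_{v\in\MP_y}\big(\langle v,\beta\rangle-\tfrac12\langle v,z\rangle\big)\le\tfrac12\big(g(t)+\sqrt t\big).
\]
Since $\E\ML_y(z/2+X)(t)\le g(4t)/2$, subadditivity gives \eqref{deficit}.

Now let $V$ be infinite. The finite restrictions satisfy \eqref{adm} with the same $h$, and $N^\Lambda\uparrow N$. Hence \eqref{median} holds for every $g^\Lambda$ with the same $b$. So it holds for $g$, and $g$ is finite. Pointwise convergence of convex functions gives $\limsup_\Lambda\gamma^\Lambda(t)\le\gamma(t)$. Then \eqref{var} follows from Fatou's lemma.
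\end{proof}

\begin{lemma}\label{lem:osc}
For $0<\tau\le T$ and $\ve>0$,
\[
\P_z\big(N[s,t]>\ve\text{ for some }s\le t\le T\text{ with }t-s\le\tau\big)\le4\ve^{-1}(\tau/T)^{1/4}g(2T).
\]
\end{lemma}

\begin{proof}
By Fatou's lemma it suffices to treat finite $V$, for which $N$ is continuous. Let $\varsigma_j$ be the minimum of $T$ and the hitting time of $j\ve/2$ by $N$. The strong Markov property and \eqref{mono} give $\E N[\varsigma_j,\varsigma_j+\tau]\le\sqrt{\tau/T}\,g(2T)$. On the event in question, either $N(T)>M$, or $N[\varsigma_j,\varsigma_j+\tau]>\ve/2$ for some $1\le j\le2M/\ve$. Its probability is thus at most $g(2T)(M^{-1}+4M\ve^{-2}\sqrt{\tau/T})$. Now optimize over $M$.
\end{proof}

\subsection{A Uniform Law of Large Numbers}

Let $(\MF_t)$ be the natural filtration. Take $2s\le T\le t$, and put $\bar N=\E(N[t+s,t+2s]\mid\MF_{t-T})$. We apply the first statement of \eqref{mono} to the RBM started at $Z(t-T)$. It shows that the conditional mean of $N[t-s,t]-N[t,t+s]$ is at most $C(s/T)\bar N$. Therefore
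\begin{equation}\label{second}
N[t-s,t]-N[t,t+s]\le C\frac sT\bar N+2\sum_{u\in\{t-s,t,t+s\}}\big|N(u)-\E(N(u)\mid\MF_{t-T})\big|.
\end{equation}
By \eqref{mono} and \eqref{var}, each term of the sum has conditional second moment at most $C(T+T^{3/2}\bar N/s)$. Thus the growth of $N$ cannot slow down much from one time window to the next. We sum this estimate over dyadic scales.

\begin{lemma}\label{lem:lln}
Let $\lambda,t>0$ and $S=t(\lambda^2t)^{-1/8}$. If $\lambda^{-2}\le s\le S$ and $\gamma\le\lambda$ on $[t,t+2S]$, then
\begin{equation}\label{upper}
\E_z\big(N[t,t+s]/s-\lambda\big)^+\le C\lambda(\lambda^2s)^{-1/7}.
\end{equation}
If $L_y(t)/t\to\ell_y\in(0,\infty)$ in $\P_z$-probability and $\vp_y=\ell_y+h_y$, then
\begin{equation}\label{limsup}
\limsup_{t\to\infty}\E_z\big|L_y[t,t+s]-\ell_ys\big|\le C\vp_y^{5/7}s^{6/7},\qquad s>0.
\end{equation}
\end{lemma}

\begin{proof}
By scaling we may take $\lambda=1$, so that $1\le s\le S=t^{7/8}$. Put $s_j=2^js$ and $\theta_j=N[t,t+s_j]/s_j$, and let $k$ be the largest index with $s_k\le S$. For $j<k$, apply \eqref{second} at time $t+s_j$, with window $s_j$ and $T=2s_j^{8/7}\le t$. Since $\E\bar N\le s_j$, Jensen's inequality gives
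\[
\E(\theta_j-\theta_{j+1})^+\le C\big(s_j/T+T^{3/4}/s_j\big)\le Cs_j^{-1/7}.
\]
Also $\E\theta_k\le1$, so \eqref{var} gives $\E(\theta_k-1)^+\le Ct^{3/4}/S=CS^{-1/7}$. Summing these bounds proves \eqref{upper}.

Under the second hypothesis, $\liminf g(t)/t\ge\vp_y$ by Fatou's lemma. The matching upper bound follows from \eqref{median} with $u=(1+\ve)t$ and $b=(\vp_y+\ve)u$. Hence $\gamma(t)\to\vp_y$, and $\E N[t,t+s]\to\vp_ys$. This makes \eqref{limsup} trivial when $\vp_y^2s<1$. Otherwise it follows from \eqref{upper} on letting $t\to\infty$ and then $\lambda\downarrow\vp_y$.
\end{proof}

\begin{prop}[{\bf Stationary Rates}]\label{prop:rates}
Every stationary distribution is a mixture of stationary distributions each of which has a rate vector as its rate. An extremal one has a rate. If $\pi$ has rate $\ell$, then $\E_\pi L(s)=\ell s$ and
\begin{equation}\label{lln}
\E_\pi|L_x(s)-\ell_xs|\le C\vp_x^{5/7}s^{6/7},\qquad x\in V,\ s>0.
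\end{equation}
\end{prop}

The main point beyond Lemma \ref{lem:lln} is that rates cannot be infinite. The proof is given in Appendix \ref{ap:rates}.

\section{Coupling of Two Stationary Solutions}\label{sec:couple}

\subsection{A Blocking Lemma}

In this subsection a superscript denotes the initial state, and all processes are driven by the same $X$. The lemma says that if the extra mass in $z-w$ and the extra mass in $z'-w$ both pass through $y$, then there is a definite chance that they are at $y$ simultaneously.

\begin{lemma}[{\bf Blocking}]\label{lem:block}
Let $M\ge2$, $1\le T\le M$, $w\in\MS$ and $z,z'\ge w$. Put $G=\E L^w(4T)+4Th$. Suppose that $G_y+(QG)_y\le M$ and
\begin{equation}\label{both}
\P\big(L^w_y(T)>1+L_y^z(T)\vee L_y^{z'}(T)\big)>1/M.
\end{equation}
Then $\MD=Z_y^z(T)\wedge Z_y^{z'}(T)-Z_y^w(T)\ge0$ satisfies $\P(\MD\ge\eta)\ge\eta$, where $\eta=\exp(-CM^{48})$.
\end{lemma}

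\begin{proof}
The hypotheses hold for all large finite restrictions, and the conclusion passes to the limit. So assume that $V$ is finite. For a continuous function $f$ with $f(0)=0$, let $\MD(f)$ be the value of $\MD$ when $X$ is replaced by $X+fRe_y$. Put
\[
\beta=e_y+Qe_y,\quad\ve_0=\frac1{4C_0},\quad\Xi=\ML(w-\ve_0\beta+X),\quad\xi=(\Xi_y+(Q\Xi)_y)(T).
\]
Since $\sum_x\beta_x\le2$, the bound \eqref{deficit} at $y$ and its neighbors gives $\E\xi\le CM$. So $\P(\xi>M_1)\le1/(4M)$ for some $M_1=CM^2\ge1$.

\emph{Step 1: a perturbation that blocks $y$.} Let $K=L^w_y$, and mark with a tilde the solutions driven by $X+KRe_y$. By uniqueness, $\tilde Z^w=Z^w$ and $\tilde L^w=L^w-Ke_y$. Thus $\tilde L_y^w=0$. By Lemma \ref{lem:reg}(4), $\tilde L_y^z=0$ as well, and
\[
\iota=\tilde Z_y^z-Z_y^w=z_y-w_y+(Q(\tilde L^w-\tilde L^z))_y
\]
is nonnegative and nondecreasing. The pair $(\tilde Z^z-\iota e_y,\tilde L^z+Ke_y)$ solves the reflection equation with input $z+X-\iota e_y$, because its $y$-coordinate is $(Z^w_y,K)$. Hence $K(T)\le\ML_y(z+X-\iota(T)e_y)(T)$. If $\iota(T)\le\ve_0$, convexity and monotonicity give
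\[
K(T)\le L_y^z(T)+\xi\,\iota(T)/\ve_0.
\]
The same argument applies to $z'$. So, on the event in \eqref{both}, the bound $\xi\le M_1$ implies $\MD(K)\ge\ve_0/M_1$.

\emph{Step 2: stability.} The state $w-\ve_0\beta+R\Xi(0)$ is at most $w$, since it vanishes where $\Xi(0)>0$. By Lemma \ref{lem:reg}(3),(4), $\Xi-Ke_y$ is therefore nonnegative and nondecreasing. Let $\omega=\zeta+X+KRe_y$, where $\zeta\in\{w,z,z'\}$. Then $\Xi-Ke_y$ is feasible for $\omega-\ve_0\beta$, so $\ML(\omega-\ve_0\beta)\le\Xi$.

Suppose that $|f-K|\le\ve\le\ve_0$ on $[0,T]$. Then $\delta=(f-K)Re_y$ satisfies $|\delta|\le\ve\beta$. By convexity, on $[0,T]$,
\[
\ML(\omega\pm\delta)\le\ML(\omega)+(\ve/\ve_0)\Xi,\qquad2\ML(\omega)\le\ML(\omega+\delta)+\ML(\omega-\delta).
\]
Thus $|\ML(\omega+\delta)-\ML(\omega)|\le(\ve/\ve_0)\Xi$, and $|\MD(f)-\MD(K)|\le2\ve(1+\xi/\ve_0)$. Choose $\ve=cM^{-4}$ so that this is at most $\ve_0/(2M_1)$ when $\xi\le M_1$.

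\emph{Step 3: change of measure.} By Lemma \ref{lem:osc} there is an integer $n\le CM^{24}$ such that, with probability at least $1-1/(4M)$, all increments of $K$ over subintervals of $[0,T]$ of length $T/n$ are at most $\ve/2$. On this event, round the values $K(jT/n)$ down to multiples of $\ve/2$ and interpolate linearly. The resulting function $f$ is within $\ve$ of $K$. Its increments between grid points are $0$ or $\ve/2$. So it belongs to a fixed family of $2^n$ functions, each with $\int_0^T\dot f^2\le n^2$. By Steps 1 and 2, some deterministic $f$ in this family satisfies
\[
\P\big(\MD(f)\ge\ve_0/(2M_1)\big)\ge2^{-n}/(2M).
\]
Jensen's inequality and \eqref{energy} give
\[
\langle v,Re_y\rangle^2\le\sum_xQ_{xy}(v_x-v_y)^2+(R^T\one)_yv_y^2\le2\ME(v)/d_y .
\]
Hence $\langle Re_y,\Gamma^{-1}Re_y\rangle\le C$. By the Cameron--Martin theorem, the law of $X+fRe_y$ on $[0,T]$ has a density with respect to that of $X$ whose second moment is at most $e^{Cn^2}$. The Cauchy--Schwarz inequality completes the proof.
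\end{proof}

\subsection{Annihilation of Discrepancies}\label{subs:ann}

Let $\Lambda\subseteq V$. Suppose that $(Z,L)$ and $(Z',L')$ solve \eqref{sp} at the nodes of $\Lambda$ with the same $X$. Here $Z,Z'$ are indexed by $\Lambda$, and $L,L'$ by $V$. We call this a \emph{stationary pair on $\Lambda$} if:
\begin{itemize}
\item $X$ is independent of $(z,z')=(Z(0),Z'(0))$;
\item $(Z,Z',dL,dL')$ is stationary in time;
\item $\E L(1)=\ell$ and $\E L'(1)=\ell'$ are rate vectors with $\ell\le\ell'$, and both $L$ and $L'$ satisfy \eqref{lln}.
\end{itemize}
For a pair we put $\vp=\ell'+h$.

Let $J$ and $J'$ be the positive and negative variations of $L-L'$, and put
\[
m=\E J(1)\le\ell,\qquad\check L=L'+J=L+J',\qquad\Delta=Z'-Z.
\]
We claim that the coordinates of
\begin{equation}\label{ann}
A=\Delta^+(0)-\Delta^+-RJ
\end{equation}
in $\Lambda$ are nondecreasing. We have $d\Delta_x=-d(R(J-J'))_x$. On $\{\Delta_x>0\}$ we have $dL'_x=0$, so $dJ'_x=0$ and $dA_x=d(QJ')_x$. On $\{\Delta_x<0\}$ we have $dJ_x=0$, so $dA_x=d(QJ)_x$. On $\{\Delta_x=0\}$ the measures $d\Delta_x$ and $d\Delta_x^+$ vanish, since $\Delta_x$ is continuous and of bounded variation. There $dJ_x\le d(QJ)_x$, and again $dA_x\ge0$. This proves the claim. The process $A$ measures the annihilation of discrepancies of opposite signs.

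The variables $\Delta_x^+(0)$ and $\Delta_x^+(t)$ have the same law, and $\Delta_x^+(t)-\Delta_x^+(0)\le(QJ)_x(t)$, which is integrable. Truncating both variables at a high level shows that their difference has mean zero. Consequently, on $\Lambda$,
\begin{equation}\label{mean}
\E A(t)=(Qm-m)t,\qquad Z\wedge Z'=z\wedge z'+X+R\check L+A.
\end{equation}
The influence of the complement of $\Lambda$ is measured by
\[
Y=\big(L-\ML^\Lambda(z+X)\big)+\big(L'-\ML^\Lambda(z'+X)\big).
\]
If $\Lambda$ is finite, both brackets are nonnegative and nondecreasing, by uniqueness and Lemma \ref{lem:reg}(4).

\begin{prop}\label{prop:key}
Consider a stationary pair on $\Lambda$, where either $\Lambda$ is finite, or $\Lambda=V$ and $Y=0$. Let $0\le\psi\le\vp$ satisfy $R\psi\ge Qm-m$ on $\Lambda$. Let $y\in\Lambda$ satisfy $\vp_y\le\kappa^{-3}$ and $m_y\ge\theta$, where $\theta\in(0,1]$. Then, with $T=C_1\theta^{-7}$,
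\[
T\psi_y+\E\big(Y_y+(QY)_y\big)(T)\ge\exp(-C\theta^{-384}).
\]
\end{prop}

\begin{proof}
Put $w=z\wedge z'$. For $\zeta\in\{w,z,z'\}$, let $L^\zeta=\ML^\Lambda(\zeta+X)$, and let $Z^\zeta$ be the corresponding RBM on $\Lambda$. Let $U=\sum_kQ_\Lambda^kA$, extended by zero. By \eqref{mean} and the hypothesis on $\psi$, we have $\E U(t)\le\psi t$. By \eqref{mean}, $\check L+U$ is feasible for $w+X$ in the network $\Lambda$, so $L^w\le\check L+U<\infty$. On the other hand, $dL^w\ge dL^z\vee dL^{z'}\ge d\check L-dY$. It follows that, at $y$,
\[
L^w-L^z\vee L^{z'}\ge J\wedge J'-Y.
\]
At $y$ we also have $Z^z\le Z+QY$ and $Z^{z'}\le Z'+QY$, and
\[
Z\wedge Z'-Z^w=A+R(\check L-L^w)\le A+Y+QU=U+Y .
\]
So the variable $\MD$ of Lemma \ref{lem:block}, for the network $\Lambda$, satisfies
\begin{equation}\label{Dupper}
\E\MD\le T\psi_y+\E\big(Y_y+(QY)_y\big)(T).
\end{equation}

We now show that discrepancies of both signs pass through $y$. At $(y,T)$,
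\[
J\wedge J'\wedge(\kappa^{-3}T)\ge J-(L-\kappa^{-3}T)^+-(L-L')^+.
\]
By \eqref{lln} and $\ell_y\le\ell_y'\le\kappa^{-3}$, the right side has mean at least $\theta T-CT^{6/7}$. If $C_1$ is large, this is at least $\theta T/2$, and $\theta T/4\ge2$. Hence $\P(J_y(T)\wedge J'_y(T)>2)\ge2\delta$, where $\delta=\kappa^3\theta/8$. We may assume that $\E Y_y(T)\le\delta$, since otherwise there is nothing to prove. The event in \eqref{both} then has probability at least $\delta$. So, with probability at least $\delta/2$, its conditional probability given $(z,z')$ exceeds $\delta/2$.

The vector $G=\E(L^w(4T)\mid z,z')+4Th$ has mean at most $4T(\ell'+m+\psi+h)\le12T\vp$. By \eqref{phi} and Markov's inequality, $(z,z')$ satisfies the hypotheses of Lemma \ref{lem:block} with $M=C\theta^{-8}$, with probability at least $\delta/4$. Thus $\E\MD\ge\eta^2\delta/4$, and the result follows from \eqref{Dupper}.
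\end{proof}

\subsection{The Influence of the Boundary}

The next lemma will be used to bound $Y$. It compares a solution with one that has slightly smaller initial queues. A disturbance must use up this difference at every node that it crosses.

\begin{lemma}\label{lem:bdry}
Let $(Z,L)$ solve \eqref{sp} at the nodes of $\Lambda\subseteq V$ and be adapted to a filtration for which $X$ is a Brownian motion. Suppose that $(Z,dL)$ is stationary and that $\E L(1)=\ell$ is a rate vector. Let $z=Z(0)$, $T>0$ and $\ve\in(0,1/2]$, and put
\[
H_x=\sup_{t\le T}\big(L_x(t)-\ML_x^\Lambda((1-\ve)z+X)(t)\big)^+,\qquad u=\E H/T\le\ell .
\]
Then, for $x\in\Lambda$,
\begin{gather}
(Qu-u)_x\ge\frac{c\,\ve}{T\vp_x}\,\P(H_x>0)^2,\label{sub}\\
\E\big(L_x-\ML_x^\Lambda(z+X)\big)(T)\le T(u_x+4\ve\vp_x).\label{err}
\end{gather}
\end{lemma}

\begin{proof}
Since $L$ is feasible, $\ML^\Lambda(z+X)\le L$. By Lemma \ref{lem:conv}, $\E\ML^\Lambda(z/2+X)(T)\le2T\vp$. Convexity gives
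\[
\ML^\Lambda((1-\ve)z+X)\le\ML^\Lambda(z+X)+2\ve\ML^\Lambda(z/2+X),
\]
and \eqref{err} follows.

For $\delta>0$, choose a bounded convex $f\in C^2(\R_+)$ with $|f'|\le2\delta$ and $f''\ge1$ on $[0,\delta]$. It\^o's formula for $f(Z_x)$, stationarity and \eqref{phi} give $\P(z_x\le\delta)\le C\delta\vp_x$. Hence $\E[z_x;\Omega']\ge c\,\P(\Omega')^2/\vp_x$ for every event $\Omega'$. Comparing the two fixed point equations gives $H\le(QH-\ve z)^+$ on $\Lambda$. Therefore $(QH-H)_x\ge\ve z_x1_{\{H_x>0\}}$. Taking expectations proves \eqref{sub}.
\end{proof}

\section{Proof of Theorem \ref{thm:local}}\label{sec:local}

In this section we take $h=\kappa^{-2}d-\ell$. Then $\vp=\kappa^{-2}d$ takes values in $[1,\kappa^{-3}]$. The same $h$ serves for every truncation.

\begin{lemma}[{\bf Moment Bounds}]\label{lem:mom}
In a finite $\kappa$-network with drift $-R\ell$ and $0<\ell\le1/\kappa$, the stationary RBM satisfies $\|L_y(t)\|_p\le C_pt$ for all $y$ and $t\ge1$. If $\ell_y\ge\kappa$, then also $\P(L_y(s)=0)\le C_ps^{-p}$ and $\|Z_y(0)\|_p\le C_p$.
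\end{lemma}

\begin{proof}
Let $p\ge2$ and $M=\|N(1)\|_p$. Then $M\ge\vp_y\ge1$, and $M$ is finite because $L\le\ML(X)$. By stationarity, $\|N(t)\|_p\le2Mt$ for $t\ge1$. The process is defined at all real times, so \eqref{second} holds for every $T\ge2s$. For $s\ge1$, take $T=2M^{2/7}s^{8/7}$ and use \eqref{lp} conditionally on $\MF_{t-T}$. This gives
\[
\big\|(N[t-s,t]-N[t,t+s])^+\big\|_p\le C_p\big(Ms^2/T+T^{3/4}M^{1/2}\big)\le C_pM^{5/7}s^{6/7}.
\]
Since $L[s,t]=R^{-1}(Z[s,t]-X[s,t])$, both $N[0,t]/t$ and $N[-t,0]/t$ tend to $\vp_y$ in probability. Summing over the windows $[0,2^j]$, as in Lemma \ref{lem:lln}, gives $M\le\vp_y+C_pM^{5/7}$. Hence $M\le C_p$. Summing instead over the windows $[-2^js,0]$ gives
\[
\big\|(\vp_y-N[-s,0]/s)^+\big\|_p\le C_ps^{-1/7}.
\]
If $\ell_y\ge\kappa$, it follows that $\P(L_y[-s,0]=0)\le C_ps^{-p/7}$, and $p$ is arbitrary. When $L_y[-s,0]>0$, the last zero of $Z_y$ before time $0$ lies in $[-s,0]$. Then $Z_y(0)\le\sup_{u\le s}X_y[-u,0]$. As $|\mu_y|$ and $\Gamma_{yy}$ are at most $C$, the bound on $\|Z_y(0)\|_p$ follows.
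\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Lemma \ref{lem:mom} applies to both $Z$ and $Z'=Z^\Lambda$. It gives the first bound and allows us to assume that $r$ is large. Put $L'_x(t)=\ell_xt$ for $x\notin\Lambda$. By Proposition \ref{prop:rates}, we obtain a stationary pair with $\ell'=\ell$ on every subset of $\Lambda$. We use the notation of Section \ref{subs:ann}.

\emph{Step 1: a region with little annihilation.} Let $\rho=\lfloor\sqrt r\rfloor$. For $0\le j<\rho$, let $\theta_j\le1$ be the maximum of $m/\vp$ over $B_{1+j\rho}(y)\subseteq\Lambda$. We will show that
\begin{equation}\label{theta}
\theta:=\theta_0\le C(\log r)^{-1/384}.
\end{equation}
Assume that $\theta>0$. Choose $j$ with $\theta_{j+1}-\theta_j\le1/(\rho-1)$, and a node $y'\in B_{1+j\rho}(y)$ at which $\theta_j$ is attained. Put $\Lambda'=B_{\rho-1}(y')$ and $\psi=(\theta_{j+1}\vp-m)^+$. On $B_\rho(y')$ we have $\psi=\theta_{j+1}\vp-m$, so $R\psi\ge Qm-m$ on $\Lambda'$. Moreover, $\psi_{y'}\le C/\rho$ and $m_{y'}\ge\theta$.

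\emph{Step 2: the boundary of $\Lambda'$.} Let $T=C_1\theta^{-7}$. Apply Lemma \ref{lem:bdry} on $\Lambda'$ to either process, with $\ve=\rho^{-1/5}$. Lemma \ref{lem:mom} gives $\|H_x\|_2\le CT$, so $\P(H_x>0)\ge cu_x^2$. Put $v=u/\vp\le1$. By \eqref{sub} and $Q\vp\le\vp$, every $x\in\Lambda'$ with $v_x>0$ has a neighbor $x'$ with
\[
v_{x'}\ge v_x+c\ve v_x^4/T.
\]
Starting from $x\in B_1(y')$, we can take $\rho-1$ such steps. Hence $v_x^4\le CT/(\ve\rho)$. Now \eqref{err} gives $\E Y_x(T)\le CT^2\rho^{-1/5}$ on $B_1(y')$, where $Y$ refers to $\Lambda'$. Proposition \ref{prop:key}, applied on $\Lambda'$ at $y'$, yields
\[
\exp(-C\theta^{-384})\le C\theta^{-14}\rho^{-1/5}.
\]
This implies \eqref{theta}.

\emph{Step 3: from rates to states.} If $L'_y(s)>0$, then $Z'_y$, and hence $\Delta_y^+$, vanishes at some time in $[0,s]$. By \eqref{ann} we then have $\Delta_y^+(0)\le A_y(s)+J_y(s)$. The right side has mean $(Qm)_ys\le C\theta s$. Lemma \ref{lem:mom} gives $\E(\Delta_y^+(0)\wedge1)\le C(\theta s+1/s)$. We optimize over $s$ and use \eqref{theta}. Exchanging the roles of $Z$ and $Z'$ treats the negative part, so
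\[
\E(|\Delta_y(0)|\wedge1)\le C(\log r)^{-1/768}.
\]
Finally, $|a|^p\le(|a|\wedge1)^{1/2}(1+|a|^p)$ for real $a$. The Cauchy--Schwarz inequality and Lemma \ref{lem:mom} give the theorem with $\alpha=1/1536$.
\end{proof}

\section{Proofs of Theorems \ref{thm:class} and \ref{thm:conv}}\label{sec:class}

Replacing $h$ by $h+d$, we assume in this section that $h\ge\kappa$.

\subsection{Uniqueness}

\begin{prop}\label{prop:uniq}
If $\pi$ and $\pi'$ are stationary with rates $\ell\le\ell'$, then $\pi$ stochastically dominates $\pi'$. In particular, a stationary distribution with a given rate is unique.
\end{prop}

\begin{proof}
The couplings of $\pi$ and $\pi'$ form a compact convex set. Running both coordinates for time $t$ with the same $X$ defines a commuting family of affine maps of this set into itself. These maps are continuous. Indeed, for bounded continuous $f$, the map $z\mapsto f(Z^z(t))\in L^2(\P)$ can be approximated in $L^2(\pi)$, and in $L^2(\pi')$, by bounded continuous maps. The resulting error in $\E f(Z(t))f'(Z'(t))$ is uniform over all couplings. The Markov--Kakutani theorem gives a common fixed point. By Proposition \ref{prop:rates}, it defines a stationary pair on $V$, with $Y=0$.

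Suppose that $2\theta:=\sup_xm_x/\vp_x>0$, and put $\psi=2\theta\vp-m$. Then $0\le\psi\le\vp$ and $R\psi\ge Qm-m$. Given $\ve\in(0,\theta)$, choose $y$ with $\psi_y\le\ve\vp_y$, and rescale so that $\vp_y=1$. The bound \eqref{lln} is invariant under scaling. Now $m_y\ge\theta$, so Proposition \ref{prop:key} gives
\[
C_1\theta^{-7}\ve\ge\exp(-C\theta^{-384}).
\]
This is false for small $\ve$. Hence $m=0$. By \eqref{ann} and \eqref{mean}, $\Delta^+$ is constant in time. On the event $\Delta_x(0)>0$, the process $Z'_x$ never vanishes, so $L'_x\equiv0$. Since $\ell'_x>0$, this event is null. Thus $Z'(0)\le Z(0)$.
\end{proof}

\subsection{Necessity of the Non-Explosion Condition}

\begin{prop}\label{prop:nec}
The rate of a stationary distribution is conservative.
\end{prop}

\begin{proof}
We first show that if $\psi>0$ and $Q\psi\le\psi$, then
\begin{equation}\label{super}
\E\ML(\kappa^{-2}/\psi+W)(T)\le\psi T.
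\end{equation}
It suffices to treat finite $V$. The covariance $\Gamma^0=(RD+DR^T)/(2\kappa)$ dominates $\Gamma$. So it is the covariance of $W+W'$ for an independent Brownian motion $W'$. Consider the stationary RBM with covariance $\Gamma^0$ and drift $-R\psi\le0$. Its regulator has mean $\psi T$. By the product form, its initial state has mean at most $\kappa^{-2}/\psi$. Jensen's inequality conditionally on $W$, together with monotonicity, gives \eqref{super}.

Now let $(Z,L)$ be stationary with rate $\ell$. Suppose that $0\le u\le\ell$ and that $Qu-u\ge\delta/\ell$ on $O=\{u>0\}$, for some $\delta>0$. Fix $\ve,T>0$. For $x\notin O$ put $F_x=\sup_{t\le T}(L_x(t)-\ell_xt)^+$. Extend $F$ to $O$ as the least nonnegative solution of $F=QF$ on $O$. Then $F_y=\sum_{x\notin O}p(y,x)F_x$, with deterministic weights $p\ge0$ that satisfy $\sum_xp(y,x)\vp_x\le\vp_y$. For $x\notin O$ we have $\E F_x/T\le\vp_x$. Also $\E F_x/T\to0$ as $T\to\infty$, because $L_x(t)/t\to\ell_x$ almost surely and in $L^1$. By dominated convergence, $\E F_y=o(T)$ for every $y$.

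With $\lambda=\kappa^{-2}/(\delta\ve)$, define
\[
K(t)=\ML\big(\kappa^{-2}/(\ve\vp)+W\big)(t)+\lambda(\vp-u)+(\ell-u)t+F,\qquad t\le T.
\]
Off $O$ we have $K\ge L$. On $O$,
\[
X(t)+RK(t)\ge-\frac{\kappa^{-2}}{\ve\vp}+\frac{\lambda\delta}{\ell}+(Qu-u)t\ge0.
\]
Lemma \ref{lem:reg}(1), applied on $[0,T]$, gives $L(T)\le K(T)$. Take expectations, use \eqref{super}, divide by $T$ and let $T\to\infty$. The result is $u\le\ve\vp$. Since $\ve$ is arbitrary, $u=0$.
\end{proof}

\subsection{Identification of Limits}

\begin{prop}\label{prop:limit}
Let $\ell$ be a conservative rate vector. Let $(Z^n,L^n)$ be RBMs with random initial states on sets $\Lambda_n\uparrow V$, not necessarily finite. Suppose that their drifts are at most $\mu$, and equal $\mu$ at each node for large $n$. Suppose also that:
\begin{enumerate}
\item[1.] for each $t$, the total variation distance between the laws of $Z^n(t)$ and $Z^n(0)$ tends to $0$;
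\item[2.] $\limsup_n\E|L^n_x(s)-\ell_xs|\le C\vp_x^{5/7}s^{6/7}$ for all $x$ and $s$.
\end{enumerate}
Then there is a stationary distribution with rate $\ell$, and the laws of $Z^n(0)$ converge to it.
\end{prop}

\begin{proof}
Let $X^n$ drive $Z^n$. By Lemma \ref{lem:osc} and hypothesis 2, each sequence $L^n_x$ is tight in the space of continuous paths. If $L_x^n(s)>0$, consideration of the first zero of $Z^n_x$ shows that
\[
Z_x^n(0)\le\sup_{[0,s]}|X^n_x|+(QL^n)_x(s).
\]
By hypothesis 2, $\limsup_n\P(L_x^n(s)=0)\to0$ as $s\to\infty$. So $Z_x^n(0)$ is tight.

Let $(Z,L,X)$ be a limit point. It solves \eqref{sp} at every node, and $X$ is a Brownian motion in the filtration generated by the triple. By hypothesis 1, $(Z,dL)$ is stationary. By Fatou's lemma, $L$ satisfies \eqref{lln}. Together with the ergodic theorem, this gives $\E L(1)=\ell$ and $L(t)/t\to\ell$ almost surely. In view of Proposition \ref{prop:uniq}, it remains to prove that $L=\ML(Z(0)+X)$.

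Fix $T$ and $\ve$, and let $H$ and $u$ be as in Lemma \ref{lem:bdry} with $\Lambda=V$. For $a\ge0$ the function $\xi\mapsto(\xi-a)^+$ is superadditive on $\R_+$. So stationarity, \eqref{lln} and $\vp\ge\kappa$ give, for $k\in\N$,
\[
\E\big(L_x(T)-kT\vp_x\big)^+\le\frac1k\,\E\big(L_x(kT)-kT\vp_x\big)^+\le C\vp_xT^{6/7}k^{-1/7}.
\]
Thus the variables $H_x/\vp_x\le L_x(T)/\vp_x$, $x\in V$, are uniformly integrable.

If $u\ne0$, choose $\theta>0$ such that $\tilde u=(u-\theta\vp)^+\ne0$. On the set $\{\tilde u>0\}$, uniform integrability bounds $\P(H_x>0)$ away from zero. On the same set $1/\vp\ge\theta/\ell$ and $Q\tilde u-\tilde u\ge Qu-u$. By \eqref{sub}, the vector $\tilde u$ violates Definition \ref{def:cons}. Hence $u=0$. Letting $\ve\downarrow0$ in \eqref{err} gives $L=\ML(Z(0)+X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
Let $\ell$ be conservative and let $\Lambda_n\uparrow V$ be finite. Since $R_{\Lambda_n}$ is invertible, Proposition \ref{prop:rates} shows that the truncation $Z^{\Lambda_n}$ has rate $\ell$ on $\Lambda_n$ and satisfies \eqref{lln}. Part 1 follows from Propositions \ref{prop:limit} and \ref{prop:uniq}. Part 3 follows from the product form of the truncations.

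By Propositions \ref{prop:rates}, \ref{prop:nec} and \ref{prop:uniq}, every stationary distribution is a mixture of the $\pi_\ell$, and every extremal one equals some $\pi_\ell$. Conversely, a stationary distribution that is absolutely continuous with respect to $\pi_\ell$ has rate $\ell$, and so equals $\pi_\ell$. Hence $\pi_\ell$ is extremal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
Let $t_n\to\infty$, take $\Lambda_n=V$, and give $Z^n(0)$ the law $t_n^{-1}\int_0^{t_n}\P_z(Z(s)\in\cdot)\,ds$. Hypothesis 1 of Proposition \ref{prop:limit} is clear, and hypothesis 2 follows from \eqref{limsup}. This proves the first assertion.

Let $\mu\le0$ and $\rho>1$. The RBM $\rho Z(\cdot/\rho^2)$ has initial state $\rho z\ge z$ and drift $\mu/\rho\ge\mu$. By Lemma \ref{lem:reg}(4), $\rho Z(t)$ stochastically dominates $Z(\rho^2t)$. Let $f$ be a bounded continuous increasing function of finitely many coordinates. Then
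\[
\E f(Z(s)/\rho)\le\E f(Z(t))\le\E f(\rho Z(s')),\qquad t/\rho^2\le s'\le t\le s\le\rho^2t.
\]
Average over $s$ and $s'$, let $t\to\infty$ using the first assertion, and then let $\rho\downarrow1$. We obtain $\E f(Z(t))\to\int f\,d\pi_\ell$. Such functions determine weak convergence.
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:rates}}\label{ap:rates}

Let $\pi$ be stationary. By the ergodic theorem, $L(t)/t$ converges $\P_\pi$-almost surely in $[0,\infty]^V$. The limit is shift invariant. By the Markov property and stationarity, it is almost surely a function $\ell(Z(0))$, and $\ell(Z(t))=\ell(Z(0))$. The conditional laws of $\pi$ given $\ell(\cdot)$ are therefore invariant at rational times, and hence at all times by continuity of paths. If $\pi$ is extremal, $\ell(\cdot)$ is almost surely constant. So it suffices to treat the case of a constant $\ell$, in which $\E_\pi L(s)=\ell s$.

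Suppose that $\ell_y=\infty$. For $\pi$-almost every $z$ we then have $g(t)/t\to\infty$, and so $\gamma(t)\to\infty$. Fix such a $z$. Put
\[
\beta(t)=\sqrt t\,\gamma(t),\qquad\lambda=2\gamma(t),\qquad S=t(\lambda^2t)^{-1/8}=t(2\beta(t))^{-1/4}.
\]
Call $t$ \emph{good} if $\beta(t+2S)\le2\beta(t)$. Let $t_n=\inf\{t\ge1:\beta(t)\ge2^n\}$. If $t\in[t_n,t_{n+1})$ is not good, then $t_{n+1}\le t+2S\le t(1+2^{1-n/4})$. So the times $t\ge1$ that are not good have finite measure for $dt/t$, and the good times have density one.

At a large good time $t$, we have $\gamma\le\lambda$ on $[t,t+2S]$, and $s=\lambda^{-1/2}$ satisfies $\lambda^{-2}\le s\le S\wedge1$. Put $\xi=N[t,t+s]/(\lambda s)$. Then $\E_z\xi\ge1/3$ by \eqref{mono}, and $\E_z(\xi-1)^+\le C\lambda^{-3/14}$ by \eqref{upper}. So $\E_z(\xi\wedge1)\ge1/4$, which gives
\[
\P_z\big(N[t,t+1]>\sqrt\lambda/8\big)\ge1/8 .
\]
Since $\lambda\to\infty$ with $t$, for every $b$ we get
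\[
\liminf_{T\to\infty}\frac1T\int_0^T\P_z(N[t,t+1]>b)\,dt\ge\frac18.
\]
Fatou's lemma and stationarity give $\P_\pi(N(1)>b)\ge1/8$ for every $b$, which is impossible. Thus $\ell$ is finite.

Since $Z(t)/t\to0$ in probability, $R\ell=-\mu$. Since $L_x(1)\ge-Z_x(0)-X_x(1)$, and the right side is positive with positive probability, $\ell>0$. Finally, \eqref{limsup} holds for $\pi$-almost every $z$. Apply the reverse Fatou lemma to the bounded functions $z\mapsto\E_z(\ell_ys-L_y[t,t+s])^+$, and use stationarity. This bounds $\E_\pi(\ell_ys-L_y(s))^+$, which equals $\frac12\E_\pi|L_y(s)-\ell_ys|$, and proves \eqref{lln}. \qed

\section{Verification of the Examples}\label{ap:ex}

\begin{proof}[Proof of the criterion in Remark \ref{rem:net}]
Let $w=\sum_{k<n}(Q^T)^ke_y$ and $M=\max_xw_x$. Then $\langle w,d\rangle\le nd_y$. Also $R^Tw\le e_y$, so $\ME(w)\le CM$. Follow the given path from a node at which $w=M$. By \eqref{energy} and the Cauchy--Schwarz inequality, $w\ge M-C\sqrt{jM}$ after $j$ steps. So $w\ge M/2$ during the first $cM$ steps. If the path is at least that long, then $M^2\le Cn$. If it ends earlier, \eqref{energy} gives $M^2\le CM$. In both cases $M\le C\sqrt n$.
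\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lattice}]
By Remark \ref{rem:net} we have a $\kappa$-network for some $\kappa$. Positive constants are conservative rate vectors. By the Choquet--Deny theorem \cite{CD}, every positive solution of $Q\ell=\ell$ has the form $\ell_x=\int e^{\langle\xi,x\rangle}\nu(d\xi)$, where $\nu$ is a finite measure on $\{\xi:\sum_aq(a)e^{-\langle\xi,a\rangle}=1\}$.

Suppose that the support of $\nu$ contains a point $\xi_0\ne0$. By irreducibility and strict concavity, $\sum_aq(a)e^{-\langle\xi_0,a\rangle/2}<1$. Let $f\le\ell$ be the part of the integral over a small neighborhood of $\xi_0$. For $a$ in the support of $q$, the ratios $f_{x-a}/f_x$ are uniformly close to $e^{-\langle\xi_0,a\rangle}$. Hence $Q\sqrt f\le(1-\delta)\sqrt f$ for some $\delta>0$. Put $u=(f-\sqrt f)^+$, which is nonzero because $f$ is unbounded. On $\{u>0\}=\{f>1\}$ we have $Qu-u\ge\delta\ge\delta/\ell$. So $\ell$ is not conservative.

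The extremal distributions are therefore the $\pi_{\lambda\one}$, $\lambda>0$. If $\zeta$ has law $\pi_\one$, then $\zeta/\lambda$ has law $\pi_{\lambda\one}$, by scaling. When $\Gamma$ is translation invariant, a translate of $\pi_{\lambda\one}$ is stationary with the same rate, so it equals $\pi_{\lambda\one}$.
\end{proof}

\begin{proof}[Proof of Remark \ref{rem:rank}]
Here $V=\N$, $Q_{k,k\pm1}=1/2$, $d=\one$ and $\mu_k=b_{k+1}-b_k$. With the convention $v_0=0$,
\[
\langle v,\Gamma v\rangle=\sum_k\sigma_k^2(v_k-v_{k-1})^2,\qquad2\ME(v)=\sum_k(v_k-v_{k-1})^2.
\]
So we have a $\kappa$-network, and \eqref{adm} holds with $h_k=2\sum_{j\le k}(\sup_i|b_i|-b_j)$. Solving the traffic equation recursively gives the stated form of $\ell$. In particular, $\ell_k=O(k)$. A vector $u$ as in Definition \ref{def:cons} would be convex in $k$, with $u_0=0$, and hence positive for all large $k$. Its second differences would then be at least a positive multiple of $1/k$. This gives $u_k/k\to\infty$, contradicting $u\le\ell$.
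\end{proof}

\end{document}
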